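# Optimal Sofas for Acute Corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the moving sofa problem for every acute corner. The largest sofa backs out of the corner if its angle is below $\theta_c=43.327\ldots^\circ$, and goes forward around it if the angle is above $\theta_c$. This proves a conjecture of He.

## 1. Moving Sofa Problem at an Acute Corner

### 1.1 Introduction

A couch can pass a sharp bend in two ways. It can swing forward through the whole turn, or it can be pushed into the tip of the bend, turned slightly the other way, and backed out. The two strategies compete in the following question.

> What is the largest area of a connected planar shape that can pass a corner of angle $\theta<\pi/2$ between two hallways of unit width?

**Definition 1.1.** Let $0<\theta<\pi/2$, $\gamma:=\pi-\theta$, $c:=\cos\theta$ and $n_\sigma:=(\sin\sigma,\cos\sigma)$. The *hallway* $L_\theta$ is the union of its two *sides*
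$$\{p:0\le p\cdot n_0\le1,\ p\cdot n_\gamma\le 1\},\qquad \{p:0\le p\cdot n_\gamma\le1,\ p\cdot n_0\le 1\}.$$
A *moving sofa* is a compact connected set $S$, a congruent copy of which can be moved inside $L_\theta$ from the first side to the second by a continuous rigid motion. Its area is $|S|$.

Moser [Mos66] posed the problem for the right angle. Gerver [Ger92] improved a construction of Hammersley [Ham68] to a sofa of area $2.2195\ldots$, and Romik [Rom18] rederived it from differential equations. After the computer-assisted bound $2.37$ of Kallus and Romik [KR18], Baek [Bae24] proved it optimal.

For acute corners, the best evidence so far is numerical. Assuming a complete monotone rotation, He [He26] computed local optima for both strategies. He conjectured that the optimal strategy switches at a critical angle near $43.327^\circ$, with area near $1.8674$ [He26, Conjecture 1]. To our knowledge, the maximum was not known for any acute angle. We determine it for all of them, with no assumption on the motion.

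**Theorem 1.2.** *There is an angle $\theta_c=43.327\ldots^\circ$ such that, up to congruence, the moving sofas of maximum area are exactly the following.*

1. *If $0<\theta<\theta_c$: the reversing sofa $\Sigma^-_\theta$ of Section 3.*
2. *If $\theta_c<\theta<\pi/2$: the forward sofa $\Sigma^+_\theta$ of Section 4.*
3. *If $\theta=\theta_c$: both sofas, each of area $1.8674\ldots$.*

With $R:=\sqrt{4-c^2}$ and $\beta:=R\theta/(2\sin\theta)$, the area of $\Sigma_\theta^-$ is
$$A_-(\theta)=\frac1{2-c}\left(\theta+\frac{\sin\theta}2+\frac{3\cot\theta}4\cdot\frac{2+c+R\cot\beta}{2-c+R\cot\beta}\right).\tag{1.1}$$
For $43^\circ\le\theta\le68^\circ$, the area of $\Sigma^+_\theta$ is
$$A_+(\theta)=\frac\varphi2+\ell+\frac{\ell-g}{2c-1}+\frac{\sin(\theta+\varphi)+\frac12\sin\varphi+g\cos\varphi}3 .\tag{1.2}$$
Here $\ell=\gamma/2-\varphi\in[0.69,\pi/4]$ and $g$ are determined by
$$g=\frac{\cos(\theta+\varphi)-\frac12(1-\cos\varphi)}{\sin\varphi},\qquad \frac1g=k\coth k\ell+\frac{c-\frac12}{\sin\theta},\qquad k^2:=\frac{c^2-\frac14}{\sin^2\theta}.\tag{1.3}$$
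The number $k$ may be imaginary, and at $60^\circ$ we take limits. Above $68^\circ$, the sofa is determined, like Gerver's, by linear differential equations and three matching conditions (Definition 4.1).

The maximum areas at $30^\circ$, $45^\circ$ and $60^\circ$ are thus approximately $2.6410$, $1.8744$ and $1.9508$. As $\theta\to0$, the maximum is asymptotic to $1.3565\ldots/\theta$.

The proof has three steps.

1. Every large sofa is either *reversing* or *forward* (Section 2).
2. Each class has a unique largest member in the relevant range.
   - (a) $\Sigma_\theta^-$ is the largest reversing sofa for $\theta\le45^\circ$ (Section 3).
   - (b) $\Sigma_\theta^+$ exists for $\theta\ge43^\circ$ (Section 4) and is the largest forward sofa there (Section 5).
3. Each class loses outside its range, and the two areas cross once (Section 6).

The numerical inequalities need only a calculator. No theorem about the right-angled problem is used.

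### 1.2 Concave Upper Bounds

> **Summary:** We bound the area by a concave quadratic functional plus error terms, and show that the concavity outweighs the errors.

The central idea is Baek's [Bae24]. He overestimates the area by a functional that is quadratic under Minkowski addition, proves it concave with Mamikon's theorem [Mna97], and checks that the candidate is a critical point. We also borrow his decomposition into a cap and a niche, and his cut of the niche into a core and two tails. Our candidates come from the balancing principle of Gerver, in the differential form given by Romik.

Baek's functional bounds the area only under an *injectivity condition* on the path of the inner corner. Its analogue fails at sharp corners, even for $\Sigma^+_\theta$. We therefore count, on each horizontal line, the points that the functional treats wrongly. The resulting errors turn out to be smaller than the Mamikon squares, so the bound applies to every competitor directly.

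## 2. Supporting Hallways

Section 2.1 restates the problem in terms of the support function. Section 2.2 introduces the horizontal slices used throughout.

### 2.1 Reduced Sofas

Let $h(\sigma):=\max_{q\in S}q\cdot n_\sigma$ and $h_p(\sigma):=h(\sigma)-p\cdot n_\sigma$. For $\sigma_1\le\sigma\le\sigma_2<\sigma_1+\pi$, sublinearity gives
$$h_p(\sigma)\sin(\sigma_2-\sigma_1)\le h_p(\sigma_1)\sin(\sigma_2-\sigma)+h_p(\sigma_2)\sin(\sigma-\sigma_1).\tag{2.1}$$
The *width in direction $\sigma$* is $h(\sigma)+h(\sigma+\pi)$. We always write $s:=\gamma-t$. The *wedge* at time $t$ is
$$T(t):=\{p:h_p(s)>1,\ h_p(-t)>1\}.$$

**Proposition 2.1.** *A compact connected set is a moving sofa if and only if it has a rotated copy $S$ such that, for some $\omega\in\mathbb R$, the widths in directions $0$ and $\gamma-\omega$ are at most $1$, and $S\cap T(t)=\emptyset$ for all $t$ between $0$ and $\omega$.*

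*Proof.* Seen from the sofa, the outer walls have normals $n_{-t}$ and $n_s$, where $t$ varies continuously from $0$ to some $\omega$. Push both walls until they touch $S$. The inner corner then recedes, and the region behind it becomes $T(t)$. Conversely, these supporting hallways vary continuously with $t$ and give a motion. ∎

Call $S$ *forward* if $\omega\ge0$ and *reversing* if $\omega\le0$.

**Definition 2.2.** Such a sofa is *reduced* if:

1. it lies in the strip $0\le y\le1$;
2. $\omega=\gamma-\varepsilon$ or $\omega=-\theta+\varepsilon$, with $0\le\varepsilon<\theta$;
3. its widths in directions $0$ and $\gamma-\omega$ equal $1$, and all other widths in directions $-t$ and $s$, for $t$ between $0$ and $\omega$, exceed $1$.

A reduced sofa lies in two unit strips at angle $\varepsilon$, so $|S|\sin\varepsilon\le1$.

**Lemma 2.3.** *A sofa with $|S|>1/\sin\theta$ is congruent to a reduced sofa of the same type.*

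*Proof.* The widths in directions $-t$ and $s$ are never both at most $1$. Start at the last time when the former is at most $1$. Stop at the first later time when the latter is at most $1$. The rotation in between lies in $(0,\gamma]$ or $[-\theta,0)$. Finally, $\sin\varepsilon<\sin\theta$ and $\varepsilon<\gamma$ give $\varepsilon<\theta$. ∎

### 2.2 Horizontal Slices

Let $S$ lie in the strip $0\le y\le1$ and touch both of its sides. For $0<|\sigma|<\pi$, the outer and inner walls with normal $n_\sigma$ are the lines
$$x=a_\sigma(y):=\frac{h(\sigma)-y\cos\sigma}{\sin\sigma},\qquad x=b_\sigma(y):=a_\sigma(y)-\frac1{\sin\sigma}.$$
Let $u(\sigma):=h\cos\sigma-h'\sin\sigma\in[0,1]$ be the height of the contact point. It is defined almost everywhere, is nonincreasing in $|\sigma|$, and satisfies $1-u(\sigma)=O(\sigma)$. Put $v:=u-\cos\sigma$ and $dm:=d\sigma/\sin^2\sigma$. Then
$$\partial_\sigma a_\sigma(y)=\frac{y-u(\sigma)}{\sin^2\sigma},\qquad \partial_\sigma b_\sigma(y)=\frac{y-v(\sigma)}{\sin^2\sigma}.\tag{2.2}$$
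So for $0<\sigma_1<\sigma_2\le\pi$ and $a:=\inf_{0<\sigma<\sigma_2}a_\sigma$,
$$a_{\sigma_1}(y)-a(y)=\int_0^{\sigma_1}(y-u)_+\,dm+\int_{\sigma_1}^{\sigma_2}(u-y)_+\,dm.\tag{2.3}$$
The integral over $y\in[0,1]$ is $\frac12\int_0^{\sigma_1}(1-u)^2dm+\frac12\int_{\sigma_1}^{\sigma_2}u^2dm$. This is Mamikon's theorem for the tangent segments that end on the sides of the strip.

A star will mark quantities of the candidate sofa. We write $\delta:=h-h^*$ and $\xi:=u-u^*$.

**Lemma 2.4.** *If the candidate has radius of curvature $\rho$ on $(0,\sigma_2)$ and $u^*(\sigma_2-)=0$, then*
$$\int_0^1(a-a^*)\,dy=\int_0^{\sigma_2}\rho\,\delta\,d\sigma-\frac12\int_0^{\sigma_2}\xi^2\,dm.$$

*Proof.* Expand the squares. Integrate the linear terms by parts, using $\xi\,dm=-d(\delta/\sin\sigma)$ and $du^*=-\rho\sin\sigma\,d\sigma$. ∎

## 3. Optimality of the Reversing Sofa

Section 3.1 constructs $\Sigma_\theta^-$, Section 3.2 derives the upper bound, and Section 3.3 maximizes it. In this section $\theta\le45^\circ$, $r\in[0,\theta]$, $\bar r:=\theta-r$, and $\mathbf x(r)=(X,Y)$ denotes the vertex of $T(-r)$.

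### 3.1 Construction

Let $\beta_0:=\arctan((2-c)/R)$ and
$$\rho(r):=\frac1{2-c}\left(1+\frac{3c}{2\sin^2\theta}\cdot\frac{\cos(\beta_0-\beta+2\beta r/\theta)}{\cos(\beta_0-\beta)}\right).$$
Substitution gives
$$\sin\theta\,\rho'(r)=c\rho(r)-2\rho(\bar r)+1,\qquad \rho(0)=\frac{1+2c}{2\sin^2\theta}.\tag{3.1}$$
The function $\rho$ first increases and then decreases. It is also positive. Indeed, at $r=\theta$ the quotient of cosines is $(1-j)/(1+j)$, where $j=\tan\beta_0\tan\beta$ increases with $\theta$. We have $j<1$ up to $30^\circ$. On $[30^\circ,45^\circ]$ we have $j<1.18$ and $3c/(2\sin^2\theta)<5.2$.

Define $\mathbf x^*$ by $\mathbf x^*(0)=(0,0)$ and $\mathbf x^{*\prime}=-\rho(r)n_r'-\rho(\bar r)n'_{\gamma+r}$. Put
$$P(r):=\mathbf x^*+n_r+\sin\theta\,\rho(\bar r)n_r',\qquad P(\gamma+r):=\mathbf x^*+n_{\gamma+r}-\sin\theta\,\rho(r)n'_{\gamma+r}.$$
By (3.1), $P'(\sigma)=\rho(\sigma)n'_\sigma$, where $\rho(\pi-r):=\rho(r)$. The figure has a horizontal axis of symmetry, and $Y^*$ is increasing.

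The height of $P(\theta)$ is $1-\int_0^\theta\rho\sin r\,dr=1-Y^*(\theta)/2$. By (3.1) it is also $Y^*(\theta)-\frac12$. Hence $Y^*(\theta)=1$ and $P(\theta)=P(\gamma)$. So $P$ traces a convex arc across the strip.

**Definition 3.1.** Let $\Sigma_\theta^-$ be the closed part of the strip between $\mathbf x^*$ and $P$.

**Proposition 3.2.** *$\Sigma^-_\theta$ is a reversing sofa of area (1.1). It consists of all points of the strip that lie on or to the left of $P$ and in no wedge.*

*Proof.* For $0<\sigma\le r$, the derivative of $\mathbf x^*(r)\cdot n_\sigma$ is
$$\rho(r)\sin(r-\sigma)+\rho(\bar r)\sin(\theta-r+\sigma)>0.$$
Hence $h^*(\sigma)-1\le\mathbf x^*(r)\cdot n_\sigma\le\cos\sigma<h^*(\sigma)$. For $r<\sigma\le\theta$, we have $(P(r)-\mathbf x^*(r))\cdot n_\sigma>0$.

With the symmetry, these show that $\mathbf x^*$ lies strictly to the left of $P$ and enters no wedge. Slices of wedges are leftward rays, and they cover all points of the strip strictly to the left of $\mathbf x^*$. Proposition 2.1 now applies with $\omega=-\theta$.

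In the formula $\frac12\oint p\cdot n$ for the area, the contributions of $P$ and $\mathbf x^*$ add up to $\int_0^\theta\rho$. The top edge adds $\frac12\sin\theta\,\rho(\theta)$. The sum is (1.1). ∎

**Lemma 3.3.** *On $(0,45^\circ]$ we have $A_-\sin\theta>1$ and $(\log A_-)'\le-3/4$.*

*Proof.* Write $(2-c)A_-=\Phi:=\theta+\frac12\sin\theta+H\cot\theta$, where
$$H=\tfrac34+\tfrac32(2\sec\theta-1+\Gamma)^{-1},\qquad\Gamma=R\cot\beta/c\le1.71\sec\theta.$$
Both $R'/R$ and $1/\theta-\cot\theta$ lie in $[0,\frac13\tan\theta]$, and $2\beta/\sin2\beta<2.4$. So $(\log\Gamma)'\ge-0.27\tan\theta$. Thus $H$ decreases, and $H\ge H(45^\circ)>1.19$.

It follows that $(2-c)A_-\sin\theta\ge\frac32(1-c^2)+1.19c>2-c$, and that
$$\Phi\left(A_-'/A_-+\tfrac34\right)=\Phi'-A_-\sin\theta+\tfrac34\Phi\le1.36-H\left(1+\cot^2\theta-\tfrac34\cot\theta\right)<0.\ ∎$$

### 3.2 The Upper Bound

Let $S$ be a reduced reversing sofa. On $[\theta,\gamma]$, replace $h$ by the support function of the point where the walls $\theta$ and $\gamma$ meet. Let $a:=\inf_{0<\sigma<\pi}a_\sigma$.

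**Lemma 3.4.** *For every $y\in\mathbb R$ there is $r_y\in[0,\theta]$ such that $b_r(y)$ is nondecreasing for $r\le r_y$, and $b_{\gamma+r}(y)$ is nonincreasing for $r\ge r_y$. This holds for all $\theta<\pi/2$.*

*Proof.* By (2.2), the first holds where $\cos r\ge1-y$ and the second where $\cos\bar r\ge y$. These ranges cover $[0,\theta]$, since $\cos r+\cos\bar r\ge1$. ∎

**Lemma 3.5.** *We have*
$$|S|\le\int_0^1a\,dy-\int_0^\theta X\,dY+\mathcal E,\qquad \mathcal E:=\frac12\int_0^\varepsilon\big(1-\cos r-u(\pi-r)\big)_+^2\,dm(r).$$

*Proof.* Let $e(y):=\sup_r\min(b_r(y),b_{\gamma+r}(y))$. Every slice of $S$ with $0\le y\le1$ is nonempty. It avoids the wedges with $r\le\theta-\varepsilon$ and satisfies $x\ge b_{\pi-\varepsilon}(y)$. By (2.2), it therefore lies between $e(y)-\int_{\pi-\varepsilon}^\pi(y-v)_+dm$ and $a(y)$. So $|S|\le\int_0^1(a-e)\,dy+\mathcal E$.

For almost every $y$, the curve $\mathbf x$ crosses height $y$ finitely often, in alternating directions, at abscissas $X_1,X_2,\ldots$. At each crossing, $X_i=b_r(y)=b_{\gamma+r}(y)$. By Lemma 3.4, this sequence first increases and then decreases.

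For $0<y<1$, the signed sum $X_1-X_2+\dots+X_{2n+1}$ is thus at most $\max X_i\le e(y)$. For $y>1$ we may take $r_y=\theta$, and for $y<0$ we may take $r_y=0$. In both cases the signed sum is at most $0$. Hence $\int X\,dY\le\int_0^1e\,dy$. ∎

### 3.3 Concavity

**Theorem 3.6.** *For $\theta\le45^\circ$, every reversing sofa has area at most $A_-(\theta)$, with equality only for $\Sigma^-_\theta$.*

*Proof.* By Lemmas 2.3 and 3.3, we may assume that $S$ is reduced. After a horizontal translation,
$$\delta(r)=f(r)+j\sin r,\qquad\delta(\gamma+r)=-g(r),$$
where $j\in\mathbb R$, and $f,g$ vanish at $0$ and $\theta$.

By the formula for $\mathbf x^{*\prime}$, the first variation of $\int X\,dY$ is $\int\rho\,\delta$. It cancels the linear term of Lemma 2.4. Thus $|S|\le A_--D+\mathcal E$ for a quadratic form $D$. The displacement of the corner is
$$\big(\delta(r)(\cos\bar r,\sin\bar r)+g(r)(-\cos r,\sin r)\big)/\sin\theta,$$
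and substituting it gives
$$\begin{aligned}2D={}&\int_0^\theta\left(f'^2+g'^2-f^2-g^2-\frac{f^2+g^2-2cfg}{\sin^2\theta}-\frac{2f'g}{\sin\theta}\right)dr\\&-\frac{2j}{\sin^2\theta}\int_0^\theta(f\sin r+g\sin\bar r)\,dr+\frac{\tan\theta-\theta}{2\sin^2\theta}\,j^2.\end{aligned}$$

In $L^2(0,\theta)$, Wirtinger's inequalities and integration by parts give
$$\|f\|\le\frac\theta\pi\|f'\|,\qquad\left|\int f'g\right|\le\frac\theta{2\pi}\|f'\|\|g'\|,\qquad\int|f|\,r\,dr\le\sqrt{\frac{\theta^5}{45}}\,\|f'\|,$$
and likewise for $g$. Taylor expansion gives $\sin^2\theta\,(\tan\theta-\theta)\ge\theta^5/3$. So the second line of $2D$ is at least $-\frac2{15}(\|f'\|+\|g'\|)^2$. Since $\theta/(\pi\sin\theta)\le1/\sqrt8$,
$$2D\ge0.679\,(\|f'\|^2+\|g'\|^2)-0.872\,\|f'\|\|g'\|\ge0.39\,\|g'\|^2.$$

The function $\rho-1.7$ changes sign at most once, from positive to negative. Also $\int_0^\theta\rho\sin r\,dr=\frac12>1.7(1-c)$. Hence $u^*(\pi-r)\ge1.7(1-\cos r)$ on $[0,\theta]$. As $u\ge0$, this gives
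$$2\mathcal E\le1.7^{-2}\int_\gamma^\pi\xi^2dm\le0.35\,\|g'\|^2.$$

So $|S|\le A_-$. Equality forces $f=g=0$, $j=0$ and $\mathcal E=0$. Then $S\subseteq\Sigma_\theta^-$, and a closed subset of $\Sigma^-_\theta$ of full area is the whole set. ∎

## 4. The Forward Sofa

In Sections 4 and 5, $43^\circ\le\theta<90^\circ$, $t\in[0,\gamma]$, and $\mathbf x(t)=(X,Y)$ denotes the vertex of $T(t)$. Section 4.1 solves the balancing equations. Section 4.2 shows that the solution is a sofa. Section 4.3 records the estimates needed for its optimality.

### 4.1 Balancing Equations

**Definition 4.1.** Take $0<\varphi<\psi\le\bar\varphi:=\gamma-\varphi$ and a Lipschitz function $\mu$ on the *core interval* $I:=[\varphi,\bar\varphi]$, of length $2\ell$. Put $\lambda(t):=\mu(s)$, $F:=\mu\sin\theta$ and $G:=\lambda\sin\theta$. Let
$$\rho:=\tfrac12,\quad\tfrac12(1+\mu),\quad\mu,\quad0\qquad\text{on}\qquad(0,\varphi),\quad(\varphi,\psi),\quad(\psi,\bar\varphi),\quad(\bar\varphi,\gamma)$$
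respectively. These data are a *solution* if
$$F'(t)=1+\lambda(t)-\rho(s)-c\mu(t),\tag{4.1}$$
$$E_1:=F(\varphi)\sin\bar\varphi-\cos\bar\varphi-F(\bar\varphi)\sin\varphi-\tfrac12(1-\cos\varphi)=0,\tag{4.2}$$
$$\int_\psi^{\bar\varphi}(\mu-1)\sin(\bar\varphi-\sigma)\,d\sigma=0,\qquad\int_\psi^{\bar\varphi}(\mu-1)\cos(\bar\varphi-\sigma)\,d\sigma=F(\varphi).\tag{4.3}$$

The definition of $\rho$ expresses the balance of side lengths
$$\rho=\mu\mathbf 1_I+(1-\rho)\mathbf 1_{(0,\psi)}.\tag{4.4}$$

**Lemma 4.2.** *Suppose that $\ell\ge0.69$, $F\ge0$ and $F'\ge\min(1,\frac{1+\lambda}2)-c\mu$ on $I$. Then $F\ge0.35$ on $[\gamma/2,\bar\varphi]$, and $F(\gamma/2-r)\ge0.35-0.51r$ for $0\le r\le0.69$.*

*Proof.* Let $j:=\min(0.35,F(\gamma/2))$. As $F'>0$ wherever $F\le0.35$, we have $F\ge j$ on $[\gamma/2,\bar\varphi]$. So for $r\le\ell$,
$$F(\varphi+r)\ge\left(\frac12+\frac j{2\sin\theta}\right)\int_0^re^{-x\cot\theta}dx.$$
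At $r=0.69$ the integral is at least $0.487$. By Jensen's inequality it is also at least $0.69e^{-0.345\cot\theta}\ge0.64\sin\theta$. So the right side is at least $0.243+0.32j>j$, which forces $j=0.35$. The last claim follows because the right side is concave and increasing in $r$. ∎

**Proposition 4.3.** *There is a solution with the following properties, and with $\psi=\bar\varphi$ if $\theta\le68^\circ$.*

1. *$\ell\ge0.69$ and $\bar\varphi\le\pi/2+0.411$. In particular $\varphi<0.506$ and $\bar\varphi>1.475$.*
2. *$0<c\mu<1$ on $(\varphi,\bar\varphi]$. For some $\sigma_0\in[\psi,\bar\varphi]$, we have $\mu<1$ before $\sigma_0$ and $\mu>1$ after it.*
3. *If $\bar\varphi>\pi/2$, then $(1-\sin\bar\varphi)\max\rho<\frac12\sin\varphi$.*

*Proof.* Put $d:=\bar\varphi-\pi/2$. Once $\varphi$, $\psi$ and $F(\varphi)\ge0$ are given, the integral form of (4.1) is a contraction, with constant
$$\frac{1-e^{-\gamma\cot\theta}}{2c}\le\frac\gamma{2\sin\theta+\gamma c}<1.$$
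So it has a unique solution, which is positive on $(\varphi,\bar\varphi]$ and continuous in the data.

**Case $\theta\le68^\circ$.** Take $\psi=\bar\varphi$, $F(\varphi)=0$ and $\ell\in[0.69,\pi/4]$. With $k$ as in (1.3) and $\nu:=(c-\frac12)/(k\sin\theta)$,
$$\mu(\gamma/2+r)=\frac1{2c-1}\left(1-\frac{\cosh kr-\nu\sinh kr}{\cosh k\ell+\nu\sinh k\ell}\right).$$
So $g:=F(\bar\varphi)$ satisfies the second equation of (1.3), and it increases with both $\theta$ and $\ell$. We check that $\mu<1$.

- If $c>\frac12$, then $1/\mu(\bar\varphi)\ge\frac4\pi\sin\theta+c-\frac12>1.09$. Also $-1.33\le\mu''<0$, and $\mu'$ can vanish only at $r\ge\nu/k>0.55$. So $\max\mu<\mu(\bar\varphi)+0.04<1$.
- If $c\le\frac12$, then $1/\mu(\bar\varphi)\ge0.973\cdot\frac4\pi\sin\theta+c-\frac12>1$. By (4.1), $\mu$ can cross the value $1$ only upward. So $\mu<1$.

Equation (4.2) reads $g=\sin2\ell-\cos2\ell\cot\varphi-\frac12\tan\frac\varphi2$. At $\ell=0.69$, the right side is below $0.511$ while $g\ge0.519$; the extreme case is $43^\circ$. At $\ell=\pi/4$, the right side exceeds $0.89$, and exceeds $0.93$ if $\theta\ge60^\circ$. It is then larger than $\sin\theta>g$. So a root exists. Property 3 follows from $\sin d\le1.13\sin\varphi$, which (4.2) gives.

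**Case $\theta>68^\circ$.** Now $d+\varphi=\pi/2-\theta<0.384$ and $2\ell=\pi/2+d-\varphi$. In (4.1), temporarily replace $1+\lambda-\rho(s)$ by its minimum with $1$. The contraction property persists. With $f:=F(\varphi)\le0.32$,
$$F(\varphi+r)\le fe^{-r\cot\theta}+\frac r{1+\frac12r\cot\theta}\le f+\frac\pi2.$$
Hence $\mu(\varphi+r)\le f+r$ for $r\ge0.4$, and $\mu(\varphi+r)\le f+r+0.06$ always. Again $\mu$ can cross $1$ only upward.

Let $E_2$ be the mean of $\mu-1$ on $[\psi,\bar\varphi]$ with weight $\sin(\bar\varphi-\sigma)$; it is $\mu(\bar\varphi)-1$ if $\psi=\bar\varphi$. Let $E_3$ be the second integral of (4.3) minus $f$. Consider the box
$$\big(\varphi,\ (\bar\varphi-\psi)/2\ell,\ f\big)\in[0,\gamma/2-0.69]\times[0,1]\times[0,0.32].$$
Add $(E_1,E_2,E_3)$ and project back to the box. By Brouwer's theorem this map has a fixed point. There each $E_i$ vanishes, except that it may be positive if its coordinate is maximal, or negative if its coordinate is minimal. We show that all three vanish.

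*Size of $\ell$.* At $\varphi=0$ we have $E_1>0$. So $\varphi>0$, and either $\ell=0.69$ or $E_1=0$. In the latter case $\sin d\le1.644\sin\varphi$, which gives $d\le1.69\varphi$, $d\le0.242$ and $2\ell\le1.67$.

*The equation $E_2=0$.* If $\psi=\varphi$, then
$$E_2\le0.32+0.06+\frac{2\ell-\sin2\ell}{1-\cos2\ell}-1<0,$$
which is impossible. If $\psi=\bar\varphi$, then $\mu\le1$ and $E_3=-f$, so $f=0$ and (4.3) holds; this suffices in place of $E_2=0$. Otherwise $E_2=0$, and $\mu-1$ changes sign at some $\sigma_0\in(\psi,\bar\varphi)$. Then
$$E_3+f=\int_\psi^{\bar\varphi}(\mu-1)\frac{\sin(\sigma-\sigma_0)}{\sin(\bar\varphi-\sigma_0)}\,d\sigma>0,$$
so $f>0$ and $E_3\ge0$. In both cases,
$$f\le\tfrac12(f+2\ell-1)^2\qquad\text{if }2\ell\le\pi/2.\tag{4.5}$$

*The value $f=0.32$ is impossible.* By (4.5) it gives $2\ell>1.479$. Then $E_1=0$, $d>\varphi-0.092$ and $\varphi<0.238$. But
$$E_1\ge0.32\cos d+\sin d-(1.891+d-\varphi)\varphi-\varphi^2/4.$$
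The right side increases with $d$, so it is at least $0.208-0.799\varphi>0$.

*The value $\ell=0.69$ is impossible.* It gives $E_1\ge0$, $\varphi<0.288$, $d=\varphi+1.38-\pi/2$, and $f<0.131$ by (4.5). If $f>0$, then $F(\bar\varphi)>\sin\theta$, so $E_1<0.131+\sin d-0.927\sin\varphi<0$. If $f=0$, then Lemma 4.2 gives $E_1<\sin d-0.35\sin\varphi<0$.

So (4.2) and (4.3) hold. As $\mu\le1$ on $[\varphi,\psi]$, the truncation of (4.1) is inactive. Finally, $\mu<2.1$, and $1-\cos d\le0.21\sin\varphi$ when $d>0$. These give properties 2 and 3. ∎

### 4.2 Construction

Fix such a solution. Extend $\mu$ to $[0,\gamma]$ by (4.1), which on $[0,\varphi]$ is a linear system for $(\mu,\lambda)$. Define $\mathbf x^*$ by $X^*(\gamma/2)=0$, $Y^*(0)=0$ and
$$\mathbf x^{*\prime}=-\lambda n_s'-\mu n'_{-t}.$$
Put
$$P(s):=\mathbf x^*+n_s+Fn'_s,\qquad P(-t):=\mathbf x^*+n_{-t}-Gn'_{-t},\qquad B(\sigma):=P(\sigma)-n_\sigma.$$
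The figure is symmetric in the $y$-axis. The equations have the following meaning.

- By (4.1), $P'=\rho(|\sigma|)n'_\sigma$ for $\sigma\ne0$. Write $P(0+)=(w,1)$.
- By (4.2), $P(\bar\varphi)=P(\gamma)$ has height $0$.
- By (4.3), $B(\psi)=\mathbf x^*(\varphi)$. Call its height $y_1$.

We call $\mathbf x^*|_I$ the *core*, and $B|_{(0,\psi]}$ and its mirror image the *tails*. The height $v^*$ of $B$ increases from $0$ to $y_1$ on $(0,\psi]$. Let $\tau$ be its inverse on $(0,y_1)$, and put $\tau(y):=\bar\varphi$ for $y\ge y_1$. Integrating (4.4) against $\cos\sigma$ and $\sin\sigma$ gives
$$P(\gamma)=(2w,0),\qquad y_1+\int_I\mu\sin\sigma\,d\sigma=1.\tag{4.6}$$

**Lemma 4.4.**

1. *$w\ge0.54$, and $G(t)>\tan(t/2)$ on $[0,\varphi]$.*
2. *On $[0,\bar\varphi)$, the ratio $\mu/\lambda$ strictly increases wherever $\mu\ge0$.*
3. *$Y^*$ strictly increases on $[0,\gamma/2]$ and is less than $1$. Also $X^*\le w$ on $[\varphi,\gamma/2]$.*

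*Proof.* (1) For $t\le\varphi$, computing $(P(s)-P(-t))\cdot n_s$ gives
$$G(t)\sin\theta+1+c/2=3w\sin s-\tfrac12\cos s.$$
By (1.3), $G(\varphi)\ge0.519$ for $\theta\le60^\circ$, and $G(\varphi)\ge0.69$ on $[60^\circ,68^\circ]$. Beyond $68^\circ$ we have $G(\varphi)\ge0.77$, by (1.3) if $\psi=\bar\varphi$ and by $\mu(\bar\varphi)>1$ otherwise.

So at $t=\varphi$ the left side is at least $1.696$. Hence $w>0$ and $9w^2+\frac14\ge1.696^2$, giving $w\ge0.54$. The identity also shows that $G(0)=3w-1/\sin\theta>0$ and that $G$ is concave on $[0,\varphi]$. Comparing with $\tan(t/2)$ at the two endpoints finishes (1).

(2) In each case of the definition of $\rho$, Proposition 4.3(2) gives $1+\lambda-\rho(s)>c\lambda$. So $F'>c(\lambda-\mu)$, and symmetrically $-G'>c(\mu-\lambda)$. Therefore $F'\lambda-G'\mu>c(\lambda-\mu)^2$.

(3) By (2), $\mu<\lambda$ for $t<\gamma/2$, so $Y^{*\prime}=\lambda\sin s-\mu\sin t>0$. Then (4.6) gives $Y^*(\gamma/2)<1$. Finally, (4.4) and Proposition 4.3(3) give
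$$X^*(t)=\int_t^s\mu\cos\sigma\,d\sigma\le\int_0^{\pi/2}\rho\cos\sigma\,d\sigma-\tfrac12\sin\varphi\le\int_0^\gamma\rho\cos\sigma\,d\sigma=w.\ ∎$$

**Definition 4.5.** Let $K^*$ be the convex body bounded by the two arcs of $P$ and the sides of the strip. Let $\Sigma^+_\theta$ be $K^*$ minus its wedges $T(t)$, $0<t<\gamma$. Put $A_+(\theta):=|\Sigma_\theta^+|$.

**Theorem 4.6.** *The part removed from $K^*$ is the region bounded by the core, the tails and the line $y=0$. The set $\Sigma^+_\theta$ is a forward sofa for every corner angle in $[\theta,\pi/2)$. For $\theta\le68^\circ$, its area is (1.2).*

*Proof.* We first make two observations.

(a) The function $j(\sigma):=\mathbf x^*(\varphi)\cdot n_\sigma-h^*(\sigma)+1$ satisfies $j''+j=1-\rho$ and $j(\psi)=j'(\psi)=j(\bar\varphi)=0$. So $j\ge0$, first on $[0,\sigma_0]$ and then on $[\sigma_0,\bar\varphi]$.

(b) For $r\in[0,t]$, the derivative of $\mathbf x^*(r)\cdot n_s$ is $\lambda(r)\sin(t-r)-\mu(r)\sin(s+r)$. If $t\le\bar\varphi$, then by Lemma 4.4(2) it changes sign at most once, from positive to negative.

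The wedges meeting height $y$ are those with $Y^*(t)>y$. These times form an interval, so the removed slice is a symmetric interval. We find its right end.

If $y=Y^*(r)$ with $r\in[\varphi,\gamma/2)$, then (a) and (b) give $\mathbf x^*(r)\cdot n_s\ge\mathbf x^*(t)\cdot n_s$ for $r\le t\le\gamma-r$. So the right end is $X^*(r)$.

If $y<y_1$, then by (2.2) the maximum of $b^*_s(y)$ over $s\le\psi$ occurs at $s=\tau(y)$. For $s>\psi$, the difference $b^*_s-b^*_\psi$ increases with height. If $t\ge\varphi$, it is nonpositive at height $y_1$ by (a). If $t<\varphi$, it is nonpositive at height $Y^*(t)$, because $\mathbf x^*\cdot n_\psi$ increases on $[0,\varphi]$. This monotonicity follows from (b): either the values at $\varphi$ and at $\gamma-\psi>\varphi$ agree, or $\psi=\bar\varphi$ and $\mu\le0$ on $[0,\varphi]$. So the right end lies on the tail.

By Lemma 4.4(3) and the convexity of the tails, the removed region lies in $[-w,w]\times[0,1)$. Every remaining point is joined horizontally to the outer boundary, so $\Sigma_\theta^+$ is connected. It is a forward sofa with $\omega=\gamma$.

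For wider corners, it suffices to show that no $p=(x,y)\in\Sigma^+_\theta$ has $h^*_p(-t)>1$ at one time and $h^*_p(s)>1$ at a later time. Otherwise the first inequality stops holding at some time $t_1$, and the second starts at some $t_2\ge t_1$. At $t_2$, (2.2) gives $Y^*\le y\le v^*(s)=Y^*-F\sin s$. So $F(t_2)\le0$ and $t_2\le\varphi$. Symmetrically $t_1\ge\bar\varphi$, a contradiction.

Finally, the formula $\frac12\oint p\cdot n$ and (4.4) give $A_+=w+\int_0^\gamma\rho$. If $\psi=\bar\varphi$, integrating (4.1) gives $(c-\frac12)\int_I\mu=\ell-g$. The abscissa of $P(\bar\varphi)-P(-\varphi)$ gives $3w=\sin\bar\varphi+\frac12\sin\varphi+g\cos\varphi$. This proves (1.2). ∎

### 4.3 Height of the Tails

For $0<\sigma<\bar\varphi$, put
$$\eta(\sigma):=v^*(\min(\sigma,\psi)),\qquad q(\sigma):=\max(\eta(\sigma),v^*(\sigma))/Y^*(\sigma).$$
Note that $\tau(y)<\sigma$ if and only if $y<\eta(\sigma)$. Since
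$$Y^*(t)=v^*(s)+F\sin s=v^*(t)+G\sin t,\tag{4.7}$$
and $Y^*\ge y_1$ on $I$, we have $q\le1$. Set $q:=1$ on $[\bar\varphi,\gamma)$. Let $\chi(t)$ equal $\frac12$ for $|t-\gamma/2|\le0.53$, equal $\frac13$ before this interval, and equal $\frac23$ after it.

**Lemma 4.7.** *Let $0<t\le\gamma/2$ and $\zeta:=\sin t/\sin s$. Then $q(t)\le\chi(t)$. If $\chi(t)=\frac13$, then $\zeta^2<\frac25$. If $\chi(t)=\frac12$, then $\zeta^2q(s)(3q(s)-2)<\frac14$.*

*Proof.* For $t\le\psi$ we have $v^*(t)\le\frac12(1-\cos t)$. By (4.7), it then suffices that $G\ge\tan\frac t2$ where $\chi=\frac13$, and $G\ge\frac12\tan\frac t2$ where $\chi=\frac12$. Both thresholds are below $0.35$, so Lemmas 4.2 and 4.4(1) apply.

If $\psi<t\le\gamma/2$, then $\theta>68^\circ$ and $F'=1-c\mu$ on $[\varphi,\gamma/2]$. So $F(\gamma/2)\ge0.59$, and hence $G(t)\ge0.59$. This exceeds twice the thresholds, while $v^*\le1-\cos t$. Also $\eta(t)/Y^*(t)\le q(\psi)$. So $q(t)\le\chi(t)$ in all cases.

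Put $r:=\gamma/2-t$. Then
$$\zeta=\frac{1-\tan r\tan(\theta/2)}{1+\tan r\tan(\theta/2)}\le e^{-2r\tan(\theta/2)}.$$
For $r\ge0.53$, the exact expression gives $\zeta^2<0.391$. Now let $r\le0.53$, $q:=q(s)$ and $f:=(1-q)Y^*(t)$.

If $\theta\le68^\circ$, then $v^*(s)\le y_1=-\cos\bar\varphi<0.4$, and $f=F\sin s\ge0.829(0.35-0.51r)$. So $q^2\le0.737$, and
$$\zeta^2q(3q-2)\le\zeta^2q^2(1-5f)_+\le0.737\,(2.12r-0.45)_+\,e^{-1.57r}<0.22.$$

If $\theta>68^\circ$, we claim that $f\ge0.7(0.35-0.51r)$. This is Lemma 4.2 when $v^*(s)\ge\eta(s)$. Otherwise $s>\sigma_0$, so $\lambda\ge1$ and $Y^{*\prime}\ge\sin s-\sin t$ throughout $[\varphi,t]$. Then $f=Y^*(t)-y_1\ge1.118(\cos r-\cos0.69)$, which implies the claim. As $Y^*<1$, we have $q\le1-f$, and
$$\zeta^2q(3q-2)\le(0.755+0.357r)(0.265+1.071r)\,e^{-2.69r}<0.24.\ ∎$$

## 5. Optimality of the Forward Sofa

Let $S$ be a reduced forward sofa with $|S|\ge1.86$. Then $\varepsilon<0.568$.

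- Section 5.1 collects consequences of connectedness and of the large area.
- Section 5.2 bounds the niche from below.
- Section 5.3 handles the part of the niche outside the cap, and incomplete rotations.
- Section 5.4 compares the remaining errors with the Mamikon squares.

The *cap* is $K:=\{p:0\le y\le1,\ h_p\ge0\text{ on }[-\gamma,\gamma]\}$, with slices $[a^{\rm L}(y),a^{\rm R}(y)]$. Put
$$b^{\rm R}:=\sup_{0<\sigma\le\bar\varphi}b_\sigma,\qquad b^{\rm L}:=\inf_{0<\sigma\le\bar\varphi}b_{-\sigma}.$$
The *niche* $N$ is the set of points with $y\ge0$ and $b^{\rm L}(y)<x<b^{\rm R}(y)$ that lie in some $T(t)$ with $0<t<\gamma$.

### 5.1 Preliminary Bounds

The sofa need not avoid the wedges with $s<\varepsilon$. The exceptions lie in
$$O:=\{p:y\ge0,\ h_p(\varepsilon)\le1,\ h_p(s)>1\text{ for some }s\in(0,\varepsilon)\}.$$
By (2.2) and $v\le1-\cos\sigma$, this set lies below height $1-\cos\varepsilon$, and
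$$|O|\le o:=\tan(\varepsilon/2)-\varepsilon/2\le\varepsilon^3/23<0.008.$$

**Lemma 5.1.** *If $p\in T(t)\setminus O$ has $y\ge0$, then $h_p>0$ on $(-t,s)$. In particular $Y\le1$.*

*Proof.* Let $s>\varepsilon$. The unit strips along the two outer walls cover the connected set $S$, and neither contains it. So some $p'\in S$ lies in both. Then $p'-p$ has positive product with $n_s$ and $n_{-t}$, hence with every normal in between.

If $s\le\varepsilon$, then $h_p(\varepsilon)>1$, so $(p'-p)\cdot n_\varepsilon>0$ for all $p'\in S$. Choose $p'$ with $(p'-p)\cdot n_{-t}>0$, and use $t+\varepsilon<\pi$. ∎

Applying $Y\le1$ at $t=\gamma/2$ gives
$$a_{\gamma/2}(1)-a_{-\gamma/2}(1)\le2\sec(\theta/2).\tag{5.1}$$
So the horizontal extent of $S$ is at most $2\sec\frac\theta2+2\tan\frac\theta2<4.83$.

Call $p=(x,y)$ *right-small* if $h_p\le1$ on $I$ or $x\ge a^{\rm R}(y)$. Define *left-small* symmetrically.

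**Lemma 5.2.** *No point with $0\le y\le0.126$ is both right-small and left-small.*

*Proof.* It suffices to show that the part of $S$ to the right of a right-small point has area below $0.93$. Suppose that $h_p\le1$ on $I\supseteq[0.506,1.475]$. Using also $h_p(0)\le1$, the area above the level of $p$ is at most
$$\tan0.253+\tfrac12(1.475-0.506)+\tfrac12\cot1.475<0.792.$$
The area below that level is less than $0.128$.

Suppose instead that $h_p(\sigma)\le0$ for some $\sigma\in(0,\gamma]$. The area is then at most $\frac12\cot\theta$ if $\sigma\ge\pi/2$, and at most $0.126\cdot4.83$ otherwise. ∎

**Lemma 5.3.** *After reflecting $S$ if necessary, no point of $S$ has $y<8o$ and $x\le b^{\rm L}(y)$.*

*Proof.* Assume $\varepsilon>0$. The reflection exchanging the initial and final strips gives another reduced forward sofa. Suppose that both versions contain such a point.

Let $V$ be the intersection of the lower sides of the two strips. A point $p\in S$ of height below $8o$ satisfies $(p-V)\cdot n_{-t}\le8o/\sin\varepsilon\le0.37\varepsilon^2$. Hence $h_V\le1+0.37\varepsilon^2$ on $[-\bar\varphi,0]$ and, by the reflected statement, on $[\varepsilon,\varepsilon+\bar\varphi]$. Also $h_V(0)=h_V(\varepsilon)=1$. Integrating in polar coordinates about $V$ gives
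$$|S|\le\tan(\varepsilon/2)+(1+0.37\varepsilon^2)^2(1.573-\varepsilon)<1.71,$$
a contradiction. ∎

We assume this conclusion from now on.

### 5.2 Counting Crossings

Put $Z:=\max(Y,0)$, $\kappa:=\cot s+\cot t$, and
$$U_{\rm R}:=\frac{Z^2-2Zv(s)}{\sin^2s},\qquad U_{\rm L}:=\frac{Z^2-2Zv(-t)}{\sin^2t}.$$
Since $b_s(y)-b_{-t}(y)=\kappa\,(Y-y)$, equation (2.2) gives $(\kappa Z^2)'=U_{\rm L}-U_{\rm R}$. Define the core and tail terms
$$\mathcal C(Z):=\frac12\int_IU_{\rm R}\,dt+\frac12\kappa Z^2\Big|_{\bar\varphi}=\frac12\int_IU_{\rm L}\,dt+\frac12\kappa Z^2\Big|_{\varphi},$$
$$\mathcal T:=\int_0^{y_1}\big(b_{\tau(y)}-b_{\bar\varphi}+b_{-\bar\varphi}-b_{-\tau(y)}\big)(y)\,dy.$$
For $\sigma\in\{s,-t\}$ with $|\sigma|<\bar\varphi$, define the errors
$$\mathcal E_1(\sigma):=\tfrac12\big(v(\sigma)-Z(t)\big)_+^2,\qquad\mathcal E_2(\sigma):=\int_{Z(t)<y<\eta(|\sigma|)}\big(v(\sigma)-y\big)_+\,dy.$$

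**Lemma 5.4.** *The following inequality and its mirror image hold:*
$$|N|\ge\mathcal C(Z)+\mathcal T+\int_0^2(b^{\rm R}-b_{\tau(y)})\,dy-\int_0^{\bar\varphi}\mathcal E_1\,dm-\int_{-\bar\varphi}^0\mathcal E_2\,dm.$$

*Proof.* Fix $p=(x,y)$ with $0<y<2$. At time $t$, say that $p$ is in state $\mathsf L$ if only $h_p(s)$ exceeds $1$, in state $\mathsf R$ if only $h_p(-t)$ does, and in state $\mathsf M$ if neither does. Almost every $p$ lies off the curve $\mathbf x$ and changes state finitely often, by transversal crossings of one wall.

Let $\mathsf n$ be the total number of transitions of three kinds:

- $\mathsf L\to\mathsf M$ during $I$;
- $\mathsf M\to\mathsf L$ after time $\bar\varphi$;
- $\mathsf R\to\mathsf M$ during $[\tau(y),\bar\varphi]$.

Let $i_1$, $i_2$, $i_3$ be the indicators of $x<b^{\rm R}(y)$, of $x>b_{-\tau(y)}(y)$, and of state $\mathsf M$ at time $\bar\varphi$. We claim that
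$$i_1+i_2+i_3-1-\mathsf n\le\mathbf 1_N(p).\tag{5.2}$$

Suppose first that $p$ lies in no wedge. If $i_1=1$, then $p$ is in state $\mathsf L$ at some time $t\ge\varphi$. So a transition of the first or second kind occurs, unless the state at $\bar\varphi$ is $\mathsf L$. Likewise, if $i_2=1$, one of the third kind occurs, unless the state at $\bar\varphi$ is $\mathsf R$. This gives (5.2).

Suppose next that $p$ lies in some wedge. The claim is clear unless $i_3=1$ and $i_1+i_2\ge1$. In that case $p$ is not in state $\mathsf M$ throughout $I$. If it were, we would have $h_p(\sigma)>1$ for some $|\sigma|<\varphi$. By (2.2) this forces $y<1-\cos\varphi<0.126$, contradicting Lemma 5.2.

So consider the last entrance to $\mathsf M$ during $I$. If it is counted in $\mathsf n$, then (5.2) follows. If not, it comes from $\mathsf R$ before time $\tau(y)$. Then $i_2=0$, $i_1=1$ and $x>b^{\rm L}(y)$, so $p\in N$. This proves (5.2).

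Now integrate over $p$. The integral of $i_1+i_2+i_3-1$ is
$$\mathcal T+\int_0^2(b^{\rm R}-b_{\tau(y)})\,dy+\int_I\int_0^2(y-v(s))\,dy\,dm(s)+\tfrac12\kappa Z^2\Big|_{\bar\varphi}.$$
Transitions to or from $\mathsf M$ occur only at heights $y\ge Z$. By (2.2) and the area formula, the first kind contributes
$$\int_I\int_Z^2(y-v(s))_+\,dy\,dm(s)=\int_I\left(\int_Z^2(y-v(s))\,dy+\mathcal E_1(s)\right)dm(s).$$
The second kind contributes $\int_0^\varphi\mathcal E_1\,dm$, and the third $\int_{-\bar\varphi}^0\mathcal E_2\,dm$. Subtracting proves the inequality. The mirror image has the same proof. ∎

### 5.3 The Niche Outside the Cap

At an acute corner the cap can overhang, so it need not contain $N$. Let $p_0=(x_0,y_0)$ be a rightmost point of $S$. Every point of the strip with $x\ge x_0$ has $h_p\le1$ on $[0,\pi]$. So the convex function $b^{\rm R}-a^{\rm R}$ is nonpositive at $y_0$. Let $y_{\rm R}\in[0,y_0]$ be the least height where it is nonpositive, and put
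$$\Omega_{\rm R}:=\int_0^{y_{\rm R}}(b^{\rm R}-a^{\rm R})\,dy,\qquad J_{\rm R}(y):=\int_0^{\bar\varphi}(y-u)_+\,dm.$$
Define $y_{\rm L}$, $\Omega_{\rm L}$ and $J_{\rm L}$ symmetrically. The next two lemmas hold on both sides.

**Lemma 5.5.**

1. *The part of $N\setminus O$ to the right of $K$ has area at most $\Omega_{\rm R}$.*
2. *$y_{\rm R}<0.319$ and $\Omega_{\rm R}\le\frac12y_{\rm R}^2\cot\theta+0.472\,y_{\rm R}^{3/2}$.*
3. *$\int_0^{y_{\rm R}}J_{\rm R}\,dy\le0.019\,y_{\rm R}$, and $J_{\rm R}(y)\le(4.27-\cot\theta)\,y$ on $[0,1]$.*

*Proof.* (1) Suppose that such a point $p\in T(t)$ has $y\ge y_{\rm R}$. Then $y>y_0$ by convexity, and $x<x_0$. So any $\sigma\in(0,\gamma]$ with $h_p(\sigma)<0$ is less than $\pi/2$. By Lemma 5.1, $\sigma\ge s$. But then (2.1) on $[0,\sigma]$ gives $h_p(s)\le1$, a contradiction.

(2) Let $y<y_{\rm R}$ and $p=(a^{\rm R}(y),y)$. Then $h_p(\sigma)=0$ for some $\sigma\in(0,\gamma]$, and $h_p(s)>1$ for some $s\le\bar\varphi$. Since $x<x_0$ and $y<y_0$, we have $\sigma>\pi/2$. By (2.1) on $[\sigma,\pi]$ we get $s<\sigma$, and (2.1) on $[0,\sigma]$ then gives
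$$y<1-\sin\sigma.\tag{5.3}$$
So $y_{\rm R}\le1-\sin\theta<0.319$.

The slope of $a^{\rm R}$ is at most $\cot\theta$. By (2.2), $b^{\rm R}(y)$ is attained at a normal whose cosine is at most $1-y$. So $b^{\rm R}(y)+\sqrt{2y-y^2}$ is nondecreasing on $[0,y_{\rm R}]$. Integrating, and using $2y-y^2\ge(2-y_{\rm R})y$, gives the bound on $\Omega_{\rm R}$.

(3) For $y<y_{\rm R}$, only normals in $(\pi/2,\bar\varphi)$ contribute to $J_{\rm R}$, so $J_{\rm R}(y)\le y\tan0.411<0.436y$. If $J_{\rm R}(y)>0$, then $\sigma<\bar\varphi$ in (5.3), so $y<0.084$. This gives the first bound.

The function $J_{\rm R}$ is convex and vanishes at $0$. By (2.3) and (5.1),
$$J_{\rm R}(1)\le2\sec\tfrac\theta2+\tan\tfrac\theta2+0.436\le4.27-\cot\theta.\ ∎$$

**Lemma 5.6.** *For every $z\in[y_{\rm R},1]$,*
$$\int_0^2(b^{\rm R}-b_{\tau(y)})\,dy\ge\int_0^z(b^{\rm R}-a_{\bar\varphi})\,dy+wz.$$

*Proof.* We slice parallel to the wall $\bar\varphi$. Use the offset $e:=x-b_{\bar\varphi}(y)\in[0,e_0]$, where $e_0:=1/\sin\bar\varphi$. Let $D$ be the set of points with such an offset, with $y\ge0$, and with $y<z$ or $x<b^{\rm R}(y)$. The function $b^{\rm R}-b_{\bar\varphi}$ is nonincreasing, is at most $e_0$ at height $z$, and vanishes for $y\ge2$. So
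$$|D|=\int_0^2(b^{\rm R}-b_{\bar\varphi})\,dy-\int_0^z(b^{\rm R}-a_{\bar\varphi})\,dy.$$

For the candidate, the offset $e^*(\sigma)$ of $B(\sigma)$ decreases from $e_0-w$ to $0$ on $(0,\psi)$, by (4.6). It satisfies $de^*=-j\,dv^*$, where $j:=\cot\sigma-\cot\bar\varphi>0$. For $S$, the line $x=b_\sigma(y)$ has the equation
$$e=e^*(\sigma)+\delta_\sigma-(y-v^*(\sigma))\,j$$
for a constant $\delta_\sigma$. So the slice of $D$ at offset $e^*(\sigma)$ has height at least $v^*+\delta_\sigma/j$. These slices contribute at least
$$\int_0^\psi(v^*j+\delta_\sigma)\,dv^*=\int_0^\psi(e^*+\delta_\sigma)\,dv^*=\int_0^{y_1}(b_{\tau(y)}-b_{\bar\varphi})\,dy.$$
The offsets in $[e_0-w,e_0]$ contribute at least $wz$. ∎

**Theorem 5.7.** *We have*
$$|S|\le\mathcal U:=|K|-\mathcal T-\mathcal C(Z)+\frac14\int_{\bar\varphi<|\sigma|<\gamma}u^2\,dm+\frac12\int_{|\sigma|<\bar\varphi}(\mathcal E_1+\mathcal E_2)\,dm,$$
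*with strict inequality if $\varepsilon>0$.*

*Proof.* Let $z_{\rm R}:=y_{\rm R}$ and $z_{\rm L}:=\max(y_{\rm L},8o)$. Let $E$ be the set of points with $y_{\rm L}\le y<z_{\rm L}$ and $a^{\rm L}(y)\le x\le b^{\rm L}(y)$. It lies in $K$ by Lemma 5.2, avoids $S$ by Lemma 5.3, and avoids $N$ by definition. So Lemma 5.5(1) gives
$$|S|\le|K|-|N|+\Omega_{\rm R}+\Omega_{\rm L}+o-|E|.$$

Insert Lemmas 5.4 and 5.6 with $z=z_{\rm R}$. The term $\Omega_{\rm R}$ is then replaced by
$$\int_0^{z_{\rm R}}(a_{\bar\varphi}-a^{\rm R})\,dy-wz_{\rm R}\le\int_0^{z_{\rm R}}J_{\rm R}\,dy+\frac12\int_{\bar\varphi}^\gamma u^2\,dm-wz_{\rm R},$$
by (2.3). The mirror argument applies with $z_{\rm L}$, since $\Omega_{\rm L}-|E|\le\int_0^{z_{\rm L}}(a^{\rm L}-b^{\rm L})\,dy$. Averaging the two bounds gives
$$|S|\le\mathcal U+o-\tfrac12(\Lambda_{\rm R}+\Lambda_{\rm L}),\qquad\text{where }\Lambda:=wz-\Omega-\int_0^zJ\,dy\text{ on each side}.$$

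If $z$ equals $y_{\rm R}$ or $y_{\rm L}$ on the respective side, Lemmas 4.4(1) and 5.5 give
$$\Lambda\ge z\,(0.521-0.537z-0.472\sqrt z).$$
This function is concave. It is at least $0.36z$ for $z\le0.064$, and it exceeds $0.026$ at $z=0.319$. So $\Lambda_{\rm R}\ge0$, and $\Lambda_{\rm L}\ge2.8\,o$ if $y_{\rm L}\ge8o$. In the remaining case $z_{\rm L}=8o<0.064$, and
$$\Lambda_{\rm L}\ge z_{\rm L}\,(0.54-2.135z_{\rm L}-0.472\sqrt{z_{\rm L}})\ge2.2\,o.$$
Hence $|S|\le\mathcal U-0.1\,o$. ∎

### 5.4 Maximizing the Upper Bound

For $0<z<1$ and $q\le1$, define
$$\Psi(z,q):=z(1-z)-3(z+q-1)_+^2-2(1-z)(z+q-1)_+.$$
Thus $\Psi=z(1-z)$ for $q\le1-z$. Also $\Psi(z,1)=-z-2z^2$, and $\Psi(\frac12,q)=q(2-3q)$ for $q\ge\frac12$.

**Lemma 5.8.** *Let $\Delta:=Y^*-Z$ and $|\sigma|<\bar\varphi$. Then*
$$\xi^2+(1-z)(\Delta^2+2\Delta\xi)-\mathcal E_1-\mathcal E_2\ge\Psi(z,q(|\sigma|))\,\Delta^2.$$

*Proof.* Put $\xi_0:=\xi+(1-z)\Delta$ and $e:=z\Delta-(1-q)Y^*$. The first two terms equal $\xi_0^2+z(1-z)\Delta^2$. Since $v\le qY^*+\xi$ and $\eta\le qY^*$,
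$$\mathcal E_1+\mathcal E_2\le(qY^*+\xi-Z)_+^2=(\xi_0+e)_+^2.$$
This settles the case $e\le0$.

If $e>0$, then $\Delta>0$ and $Z<qY^*$. The integral $\mathcal E_2$ stops at or below $qY^*$, so the bound improves by $\frac12\xi_+^2$. The left side of the claim is then at least
$$z(1-z)\Delta^2-e^2-2e\big(\xi_++(1-z)\Delta\big)+\tfrac12\xi_+^2\ \ge\ z(1-z)\Delta^2-3e^2-2e(1-z)\Delta.$$
Finally $\Delta\le Y^*$, so $e\le(z+q-1)\Delta$. ∎

**Theorem 5.9.** *For $43^\circ\le\theta<90^\circ$, every forward sofa has area at most $A_+(\theta)$, with equality only for $\Sigma_\theta^+$. The function $A_+$ is nondecreasing.*

*Proof.* First let $|S|\ge1.86$. As $1.86>1/\sin\theta$, we may assume that $S$ is reduced.

Consider the quadratic functional $\mathcal Q(h):=|K|-\mathcal T-\mathcal C(Y)$, with $Y$ in place of $Z$. Differentiating $\int_0^Yb_s\,dy$ in $t$ shows that $\mathcal C(Y)$ is the signed area bounded by $\mathbf x|_I$, the lines $b_{\pm\bar\varphi}$ and the line $y=0$. So $\mathcal Q(h^*)=A_+$ by Theorem 4.6.

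In the first variation of $\mathcal T+\mathcal C(Y)$ at $h^*$, the contributions of the lines $b_{\pm\bar\varphi}$ cancel. On each side, $\int_I\mu\,\delta+\int_0^\psi(1-\rho)\delta$ remains. By (4.4) and Lemma 2.4, the first variation of $\mathcal Q$ therefore vanishes.

Since $\kappa Z^2\to0$ at $t=0$ and $t=\gamma$, integration by parts gives
$$2\,\mathcal C(Z)=\int_0^\gamma\Big[(1-\chi-\mathbf 1_{t<\varphi})U_{\rm R}+(\chi-\mathbf 1_{t>\bar\varphi})U_{\rm L}\Big]dt+\int\kappa Z^2\,d\chi.$$
Expand this about the candidate, in the variables $Z-Y^*$ and $\xi$. By (4.7), the coefficient of $Z-Y^*$ is nonnegative. On $I$ this holds because $F,G\ge0$. For $t<\varphi$ the coefficient is a positive multiple of $Y^{*\prime}$, and the case $t>\bar\varphi$ is symmetric.

As $Z\ge Y$, the linear terms of $|K|-\mathcal T-\mathcal C(Z)$ are at most those of $\mathcal Q$, which vanish. Moreover $d\chi\ge0$, and $u^*=0$ for $|\sigma|>\bar\varphi$. We obtain
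$$\mathcal U\le A_+-\frac12\int_0^\gamma\left(\frac{\mathcal R(s,\chi)}{\sin^2s}+\frac{\mathcal R(-t,1-\chi)}{\sin^2t}\right)dt.$$
Here $\mathcal R(\sigma,z)$ is the left side of Lemma 5.8 if $|\sigma|<\bar\varphi$. Otherwise
$$\mathcal R(\sigma,z):=\tfrac12\xi^2-z(\Delta^2+2\Delta\xi)\ge\Psi(z,1)\Delta^2.$$

For $t\le\gamma/2$, Lemmas 4.7 and 5.8 bound the integrand from below by
$$\frac{\Delta^2}{\sin^2t}\Big(\chi(1-\chi)+\zeta^2\,\Psi(\chi,q(s))\Big).$$
The bracket is at least $\frac29-\frac59\zeta^2$ where $\chi=\frac13$, and at least $\frac14-\zeta^2q(s)(3q(s)-2)_+$ where $\chi=\frac12$. Both are positive by Lemma 4.7. The case $t\ge\gamma/2$ is symmetric. Hence $|S|\le A_+$.

Equality forces $\varepsilon=0$ and $\Delta=0$. Then $\mathcal R\ge\frac12\xi^2$, so $\xi=0$. Thus $h=h^*$ on $[-\gamma,\gamma]$ after a horizontal translation. So $S$ is a closed subset of $\Sigma_\theta^+$ of full area, and $S=\Sigma^+_\theta$.

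At $43^\circ$, the equations (1.3) have the root $\varphi=0.5024\ldots$, which gives a sofa of area $1.8660\ldots$. By Theorem 4.6, this sofa passes every wider acute corner. So $A_+(\theta)>1.86$, which covers the sofas with $|S|<1.86$. The same argument shows that $A_+$ is nondecreasing. ∎

In particular, $\Sigma^+_\theta$ does not depend on the solution chosen in Proposition 4.3. The sofa determines $\varphi$, as the angle of its upper arcs of radius $\frac12$. So the root of (1.3) is unique, and hence continuous in $\theta$ on $[43^\circ,68^\circ]$.

## 6. The Phase Transition

Two lemmas exclude each class outside its range. We then assemble the proof of the main theorem.

**Lemma 6.1.** *For $\theta>45^\circ$, every reversing sofa has area at most $A_-(45^\circ)=1.8037\ldots$.*

*Proof.* Assume $|S|>1.8$. Then we may take $S$ reduced, with $\varepsilon<\pi/4$. Let $r\in[0,\pi/4-\varepsilon]$ and $r':=r+\theta-\pi/4$. If a point $p\in S$ had $h_p(r)>1$ and $h_p(\gamma+r')>1$, then Lemma 3.4 would put it in $T(-r'')$ for some $r''\in[r,r']$. This is impossible. Since $\gamma+r'=3\pi/4+r$, the set $S$ is a reversing sofa for the angle $45^\circ$. Apply Theorem 3.6. ∎

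**Lemma 6.2.** *For $\theta<43^\circ$, every forward sofa has area less than $A_-(\theta)$.*

*Proof.* By Lemmas 2.3 and 3.3, we may assume that $S$ is reduced. Let $\gamma':=137^\circ$, and let $d:=\gamma-\gamma'$ be measured in radians. Given $t'\in(0,\gamma'-\varepsilon)$ and $s':=\gamma'-t'$, split $d=d_1+d_2$ so that
$$j:=\tan\frac{t'}2\tan\frac{d_1}2=\tan\frac{s'}2\tan\frac{d_2}2.$$
Then $j\le\frac12\tan\frac{\gamma'}4\tan\frac d2\le0.179d$.

Every $p\in S$ has $h_p(0)\le1$, and also $h_p(-t'-d_1)\le1$ or $h_p(s'+d_2)\le1$. By (2.1),
$$\min\big(h_p(-t'),h_p(s')\big)\le\frac{1+j}{1-j}\le e^{0.365d}.$$
So $e^{-0.365d}S$ is a forward sofa for the angle $43^\circ$. We have $A_+(43^\circ)<1.867$ and $A_-(43^\circ)=1.8805\ldots$. Theorem 5.9 and Lemma 3.3 now give
$$|S|\le e^{0.73d}A_+(43^\circ)<e^{0.75d}A_-(43^\circ)\le A_-(\theta).\ ∎$$

*Proof of Theorem 1.2.* For $\theta<43^\circ$, the unique maximizer is $\Sigma_\theta^-$, by Theorem 3.6 and Lemma 6.2. For $\theta>45^\circ$ it is $\Sigma_\theta^+$, by Theorem 5.9 and Lemma 6.1.

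On $[43^\circ,45^\circ]$, Theorems 3.6 and 5.9 show that the maximum is $\max(A_-,A_+)$, and that only $\Sigma^-_\theta$ and $\Sigma^+_\theta$ can attain it. The difference $A_--A_+$ is continuous and strictly decreasing. It is positive at $43^\circ$ and negative at $45^\circ$, so it has exactly one zero $\theta_c$. Evaluating (1.1)–(1.3) places this zero between $43.327^\circ$ and $43.328^\circ$, where both areas are $1.8674\ldots$. ∎

## Appendix. Table of Symbols

| Symbol | Meaning | Location |
|---|---|---|
| $\theta,\gamma,c,n_\sigma$ | Corner angle, $\pi-\theta$, $\cos\theta$, unit normal | Definition 1.1 |
| $h,h_p,T(t),s$ | Support functions, wedge, $\gamma-t$ | Section 2.1 |
| $\varepsilon$ | Angle missing from a full rotation | Definition 2.2 |
| $a_\sigma,b_\sigma$ | Outer and inner walls | Section 2.2 |
| $u,v,dm$ | Contact height, $u-\cos\sigma$, $d\sigma/\sin^2\sigma$ | Section 2.2 |
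| $\delta,\xi$ | Deviations of $h$ and $u$ from the candidate | Section 2.2 |
| $\varphi,\bar\varphi,\psi,\ell,\mu,\lambda,F,G$ | Data of the forward sofa | Definition 4.1 |
| $w,y_1,\tau$ | Half of the top edge, tail height, tail normal | Section 4.2 |
| $\eta,q,\chi$ | Tail level, relative tail height, weight | Section 4.3 |
| $K,N$ | Cap and niche | Section 5 |
| $\mathcal C,\mathcal T,\mathcal U$ | Core term, tail term, upper bound | Sections 5.2, 5.3 |
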